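\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,cite,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{identity}{Identity}
{\theoremstyle{remark}\newtheorem{rem}{Remark}[section]}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bra}[1]{\langle\,#1\,|}
\newcommand{\ket}[1]{|\,#1\,\rangle}
\newcommand{\moy}[1]{\langle\,#1\,\rangle}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
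\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}

\begin{document}

\begin{center}
\textbf{\Large The XXX spin chain in zero field:}

\smallskip
\textbf{\Large logarithmic correction to the spin correlations}

\vspace{20pt}
Claude. Autonomous unpublished manuscript
\end{center}

\vspace{15pt}

\begin{abstract}
We prove that the ground-state spin-spin correlation function of the antiferromagnetic XXX spin-1/2 chain at distance $r$, multiplied by $(-1)^r$, lies between two positive multiples of $\sqrt{\ln r}/r$. This establishes, up to the amplitude, the asymptotic law predicted by renormalization group arguments in 1989. The bounds hold for the infinite chain, for periodic chains of even length, and in the bulk of open chains with free ends. For the open chain of odd length $N$ we also show that the alternating magnetization is of order $(\ln N)^{1/4}/\sqrt N$. The proof starts from the scalar product formula for Bethe states. We rewrite the form factor between the ground state and the lowest triplet in terms of determinants of positive operators, and show that its square is of order $\sqrt{\ln N}/N$. We then show, in the loop representation of the chain, that this single form factor fixes the order of magnitude of the whole correlation function.
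\end{abstract}

\section{Introduction}

The long-distance behavior of the correlation functions of the Heisenberg chain is one of the oldest problems in the theory of quantum integrable models. For the isotropic antiferromagnet in zero magnetic field, the expected answer is
\begin{equation}\label{prediction}
  \moy{\sigma^z_j\,\sigma^z_{j+r}}\ \sim\ (-1)^r\,\sqrt{\frac{2}{\pi^3}}\ \frac{\sqrt{\ln r}}{r},\qquad r\to\infty .
\end{equation}
The power of $r$ goes back to Luther and Peschel \cite{LutP75}. The factor $\sqrt{\ln r}$ is attributed to a marginally irrelevant perturbation of the continuum theory and was predicted in \cite{AffGSZ89,GiaS89,SinFS89}. The amplitude was proposed in \cite{Aff98,Luk98}. These arguments assume an effective field theory for the lattice model; see \cite{HalHM95} for a numerical test of the logarithm.

Much work has been devoted to deriving such laws from the exact solution. Correlation functions can be written as multiple integrals \cite{JimMMN92,KitMT00}, whose number grows with $r$. They can also be expanded in form factors, which are determinants \cite{KitMT99} thanks to Slavnov's scalar product formula \cite{Sla89}. It is with applications of this kind in view that Kitanine, Maillet, Niccoli and Terras \cite{KitMNT17} extended the scalar product formula to the separate states of the open XXX chain; see \cite{Nic21} for the multiple integrals that follow. In a non-zero bulk field, the large-size behavior of the form factors is known \cite{KitKMST11a}, and their summation reproduces the predicted power laws under hypotheses on the convergence of the series \cite{KitKMST11b,Koz18b}. In zero field there is a second difficulty, since the Bethe roots spread over the whole real line. The two-spinon form factors were computed from the determinants in \cite{KitK19} for spinons of finite rapidity, by means of a condensation property of the roots. The states that matter for \eqref{prediction}, however, have their spinons at the two ends of the distribution of roots, where the roots do not condense.

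Rigorous estimates have so far come from probability theory. The chain is related to the critical random-cluster model with cluster weight $4$ \cite{BaxKW76,AizN94}, and crossing estimates for this model give polynomial bounds with unspecified exponents \cite{DumST17,DumLM18}; see \cite{Rya26} for the XXZ chain and a recent survey. The convergence of the six-vertex height function to the Gaussian free field \cite{DumKLM26} was used in \cite{Che26} to show that the two-arm exponent is $1/2$. For the chain this corresponds to a decay $r^{-1+o(1)}$, which is the best previous estimate known to us. The loops have since been shown to converge to CLE(4) \cite{Ave26}. A logarithmic factor cannot be read from the scaling limit, because it results from the accumulation, over all scales, of corrections which vanish in that limit.

\medskip
In this paper we prove that there are constants $0<c<C<\infty$ such that
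\begin{equation}\label{main-intro}
  c\,\frac{\sqrt{\ln r}}{r}\ \le\ (-1)^r\moy{\sigma^z_j\,\sigma^z_{j+r}}\ \le\ C\,\frac{\sqrt{\ln r}}{r},\qquad r\ge2 .
\end{equation}
The precise statement, which includes finite periodic chains and open chains with free ends, is Theorem~\ref{th-main}. We do not obtain the amplitude in \eqref{prediction}, nor the existence of the corresponding limit, and we do not treat boundary fields.

The proof avoids summing the form factor series. We study only the form factor $F_N$ between the ground state and the lowest triplet of the periodic chain of length $N$. The Bethe roots of these two states interlace, and this turns the Slavnov matrix into a weighted graph Laplacian plus a positive diagonal matrix. Positivity then lets us compare it with the Cauchy random walk killed outside an interval of length $\frac2\pi\ln N$, without precise knowledge of the outermost roots. We find $F_N^2\asymp\sqrt{\ln N}/N$, the logarithm being a Fisher--Hartwig term for this walk. Next we show that $F_N$ is comparable to the probability that the loop through a given point has size at least $N$, and that the correlation at distance $N$ is comparable to the square of this probability. This step uses the crossing estimates of \cite{DumST17}, but no scaling limit.

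Section~\ref{sec-model} recalls the algebraic framework. Section~\ref{sec-roots} describes the Bethe roots of the two states, and Section~\ref{sec-ff} determines the order of $F_N$. The correlation functions are treated in Section~\ref{sec-corr}. Two appendices contain the construction of the Bethe roots and the evaluation of two Wiener--Hopf determinants.

\section{The XXX spin chain}\label{sec-model}

We consider the periodic chain of even length $N=2n$, and the open chain of arbitrary length $N$ with free ends:
\begin{equation}
  H=\sum_{j=1}^{N}\vec\sigma_j\cdot\vec\sigma_{j+1}\quad(\vec\sigma_{N+1}=\vec\sigma_1),
  \qquad
  H^{\rm op}=\sum_{j=1}^{N-1}\vec\sigma_j\cdot\vec\sigma_{j+1}.
\end{equation}
The subspace with $M$ spins down is called sector $M$. The letters $c,C$ denote positive constants which may change from line to line and are absolute unless stated otherwise. We write $f\asymp g$ for $cg\le f\le Cg$.

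\subsection{Bethe states and their scalar products}

Let $R(u)=u+iP$, with $P$ the permutation of $\mathbb C^2\otimes\mathbb C^2$. For inhomogeneity parameters $\xi_l$, the monodromy matrix is
\begin{equation}
  R_{0N}(u-\xi_N-\tfrac i2)\cdots R_{01}(u-\xi_1-\tfrac i2)=\begin{pmatrix}A(u)&B(u)\\ C(u)&D(u)\end{pmatrix}.
\end{equation}
We set $\cT(u)=A(u)+D(u)$, $a(u)=\prod_l(u-\xi_l+\frac i2)$ and $d(u)=\prod_l(u-\xi_l-\frac i2)$. In the homogeneous case $\xi_l=0$, the transfer matrix $\cT(u)$ commutes with $H$ and with the spin rotations. Moreover $\cT(u)^\dagger=\cT(u)$ and $B(u)^\dagger=-C(u)$ for real $u$, and $R(0)=iP$ gives
\begin{equation}\label{inverse}
   B(i/2)=\sigma_1^-\,\cT(i/2).
\end{equation}
The Hamiltonian $H^{\rm op}$ commutes with $\cT^{\rm op}(u)=\tr_0[R_{0N}\cdots R_{01}R_{01}\cdots R_{0N}]$, where all the arguments are $u-\frac i2$ \cite{Skl88}.

To a polynomial $Q(u)=\prod_{j=1}^M(u-\la_j)$ with distinct real roots we associate
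\begin{equation}\label{TQ}
  \fa(u)=\frac{d(u)\,Q(u+i)}{a(u)\,Q(u-i)},\qquad
  t(u)=a(u)\,\frac{Q(u-i)}{Q(u)}\,\big(1+\fa(u)\big).
\end{equation}
Let $\ket0$ be the state with all spins up. If the Bethe equations $\fa(\la_j)=-1$ hold, then $\cT(u)$ acts on $\prod_jB(\la_j)\ket0$ as multiplication by $t(u)$. In this case the formulas of Slavnov \cite{Sla89,KitMT99} and of Gaudin and Korepin \cite{Kor82} read, up to factors of modulus one,
\begin{align}
 \bra0\prod_{j=1}^MC(\la_j)\prod_{k=1}^MB(u_k)\ket0
   &=\prod_{j=1}^M d(\la_j)\ \frac{\det\big[\partial t(u_k)/\partial\la_j\big]}{\det\big[1/(u_k-\la_j)\big]},\label{Slavnov}\\
 \bra0\prod_{j=1}^MC(\la_j)\prod_{k=1}^MB(\la_k)\ket0
   &=\prod_{j=1}^M \frac{a(\la_j)d(\la_j)Q(\la_j+i)}{Q'(\la_j)}\notag\\
   &\quad\times\det\big[-i(\ln\fa)'(\la_j)\,\delta_{jk}+2\pi K(\la_j-\la_k)\big].\label{Gaudin}
\end{align}
Here the $u_k$ are arbitrary, and $K(x)=\frac1{\pi(1+x^2)}$. The Fourier transform of $K$ is $e^{-|k|}$, so that $K$ is a positive definite kernel.

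\subsection{Positivity of the transfer matrix}\label{sec-pos}

Take $\xi_l=-iy_l$ with $-\frac12<y_l<\frac12$. At $u=0$ the factors of the monodromy matrix are
\begin{equation}\label{Rplus}
  -iR_{0l}=(\tfrac12+y_l)P_{0l}-(\tfrac12-y_l)(1-P_{0l})=\sigma_0^z\,R^+_{0l}\,\sigma^z_l=\sigma^z_l\,R^+_{0l}\,\sigma_0^z ,
\end{equation}
where $R^+$ is the six-vertex matrix with positive weights $\frac12+y_l$, $\frac12-y_l$, $1$. If we use the last two expressions alternately along the product, the matrices $\sigma_0^z$ cancel. With $Z=\prod_{l\text{ odd}}\sigma^z_l$, it follows that $(-1)^{n-M}Z\cT(0)Z$ has non-negative entries in sector $M$. It is irreducible and has a positive diagonal. By the Perron--Frobenius theorem, $\cT(0)$ has in each sector a simple eigenvalue whose modulus is strictly larger than all others. We call it the dominant eigenvalue.

In each sector $ZHZ$ is irreducible with non-positive off-diagonal entries, so its lowest eigenvector is unique and positive. By commutativity, the state of lowest energy in a sector is therefore the dominant eigenvector of the homogeneous $\cT(0)$. The same argument applies to $H^{\rm op}$ and $\cT^{\rm op}(0)$, for left and right eigenvectors.

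For $s=0,1$ let $\psi_s$ be the normalized state of lowest energy of $H$ in sector $n-s$. The vector $\psi_0$ is the unique ground state and is a singlet \cite{LieM62}. Similarly, the lowest state $\psi^{\rm op}$ of $H^{\rm op}$ in sector $\lfloor N/2\rfloor$ is a ground state. The form factor that we shall study is
\begin{equation}
   F_N=\big|\bra{\psi_0}\sigma_1^-\ket{\psi_1}\big| .
\end{equation}

\section{Ground state and lowest triplet by Bethe ansatz}\label{sec-roots}

From now on the chain is homogeneous, except in Appendix~\ref{app-roots}.

\subsection{Characterization in terms of counting functions}

Let $s\in\{0,1\}$ and $M=n-s$. Given real numbers $\la_1<\dots<\la_M$, we define
\begin{equation}
 z(x)=2N\arctan 2x-2\sum_{j=1}^M\arctan(x-\la_j),\quad
 \cN(x)=\frac12\sum_{j=1}^M\sgn(x-\la_j),\quad \eps=z-2\pi\cN .
\end{equation}
Then $\fa=(-1)^Me^{iz}$ on the real line, so that the Bethe equations follow from
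\begin{equation}\label{logBethe}
   z(\la_j)=\pi(2j-M-1),\qquad 1\le j\le M .
\end{equation}

Let $G$ be the convolution of $p(x)=\frac{1}{2\pi(x^2+1/4)}$ with $\frac1{2\cosh\pi x}$. Its Fourier transform is $(1+e^{|k|})^{-1}$, so that $1-G$ is the convolution inverse of $1+K$. Like its two factors, $G$ is positive, even, and decreasing on $\RR_+$. Hence
\begin{equation}\label{G}
  \int G=\frac12,\qquad \int|G'|=2G(0)=\frac{2\ln2}{\pi}<\frac12,\qquad |G^{(j)}(x)|\le \frac{C}{(1+|x|)^{2+j}}\quad(j\le2).
\end{equation}
Moreover $G$ is analytic for $|\Im u|<1$, and $\int|G'(x+iy)|\,dx\le C$ for $|y|\le\frac12$. The sum in the definition of $z$, with its factor $2$, equals $2\pi K*\cN=K*(z-\eps)$. Solving for $z$ we obtain
\begin{equation}\label{NLIE}
   z(x)=N\arctan\sinh\pi x+(G*\eps)(x).
\end{equation}
This is the real form of the integral equation of \cite{deVW85,KluBP91,DesV92}. We put
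\[
  Y(x)=\pi n-N|\arctan\sinh\pi x|=2N\arctan e^{-\pi|x|}.
\]

\begin{proposition}\label{prop-roots}
Let $N\ge6$ and $E_s=\pi(1+s)$. The system \eqref{logBethe} has a solution $\la_1<\dots<\la_M$ whose Bethe vector is a non-zero multiple of $\psi_s$, and such that
\begin{enumerate}
\item[(i)] $|\eps|\le E_s$ on $\RR$;
\item[(ii)] $\{x:\ |z(x)|\le\pi(M-1)\}=[\la_1,\la_M]$, and $z'\ge Y\ge E_s/2$ on this interval.
\end{enumerate}
\end{proposition}

The description of $\psi_s$ by real roots is due to Yang and Yang \cite{YanY66}; see also \cite{Koz18a,DumKKMT22}. Since we need bounds which remain valid up to the last root, we give a proof in Appendix~\ref{app-roots}.

We attach an index $s$ to the functions $Q,t,\fa,z,\cN,\eps$ of this solution. We keep the notation $\la_1,\dots,\la_n$ for the roots of $Q_0$, and call $\mu_1,\dots,\mu_{n-1}$ the roots of $Q_1$. Until the end of Section~\ref{sec-ff}, $N$ is large and
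\begin{equation}
   \La=\frac{\ln N}{\pi},\qquad \varrho(x)=\frac{e^{\pi|x|}}N=e^{-\pi(\La-|x|)} .
\end{equation}
We have $Y\asymp1/\varrho$. By \eqref{NLIE} and (i), $E_s/2\le Y\le 3E_s/2$ at the first and last roots. These roots are therefore at bounded distance from $-\La$ and $\La$, and between them
\begin{equation}\label{density}
   z_s'\asymp1/\varrho,\qquad |z_s''|\le C/\varrho,\qquad |\eps_s|\le\pi .
\end{equation}
In particular, the spacing of consecutive roots is of order $\varrho$. We set $\La'=\La-C_0$, where the constant $C_0$ is large enough for $[-\La'-2,\La'+2]$ to lie between the extreme roots of both states, and for \eqref{a-small} below to hold. The number of roots outside $[-\La',\La']$ is bounded. We call them outer roots.

We introduce the measures
\begin{equation}
  \nu_0=\sum_{j=1}^n\frac{2\pi}{z_0'(\la_j)}\,\delta_{\la_j},\qquad
  \nu_1=\sum_{k=1}^{n-1}\frac{2\pi}{z_1'(\mu_k)}\,\delta_{\mu_k},\qquad
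  d\nu_\La=\mathbf 1_{[-\La,\La]}\,dx,
\end{equation}
and, for $f\in C^1(\RR)$, the norm $\|f\|_\La=\int_\RR e^{-\pi|\La-|x||}\,(|f|+|f'|)\,dx$.

\begin{lemma}\label{lem-sum}
For $s=0,1$,
\begin{equation}\label{sum}
   \Big|\int f\eps_s\,d\nu_\La\Big|\le C\|f\|_\La,\qquad \Big|\int f\,d(\nu_s-\nu_\La)\Big|\le C\|f\|_\La .
\end{equation}
\end{lemma}

\begin{proof}
At bounded distance from $\pm\La$ we have $|f|\le C\|f\|_\La$. This controls the contributions of $|x|\ge\La'$, as well as the boundary terms below. On $[-\La',\La']$ the function $\eps_s$ jumps from $\pi$ to $-\pi$ at each root, so that $\eps_s^2$ is continuous, and
\[
  \eps_s\,dx=\frac{d(\eps_s^2)}{2z_s'},\qquad d\nu_\La-d\nu_s=\frac{d\eps_s}{z_s'} .
\]
We integrate by parts and use $|(f/z_s')'|\le C\varrho\,(|f|+|f'|)$, which follows from \eqref{density}.
\end{proof}

\subsection{Interlacing of the Bethe roots}

Let $\vartheta=z_1-z_0$. By \eqref{NLIE}, $\vartheta=G*(\eps_1-\eps_0)$.

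\begin{proposition}\label{prop-interlace}
We have $\la_1<\mu_1<\la_2<\dots<\mu_{n-1}<\la_n$, and the gaps in this sequence are of order $\varrho$. Moreover $|\vartheta|\le\pi-c$ on $[\la_1,\la_n]$, and
\begin{equation}\label{shift}
   |\vartheta(x)|\le\frac{C}{1+\La-|x|},\qquad |\vartheta'(x)|\le\frac{C}{(1+\La-|x|)^2},\qquad |x|\le\La .
\end{equation}
\end{proposition}

\begin{proof}
Let $\vartheta_*=\sup|\vartheta|$. For $x<\mu_{n-1}$, Proposition~\ref{prop-roots} gives $\eps_1\le\pi$ and $\eps_0\ge-\pi$. For $x>\mu_{n-1}$ we have $\cN_0-\cN_1\le\frac12$, so that $\eps_1-\eps_0\le\vartheta_*+\pi$. Together with the symmetric lower bounds, this gives $|\eps_1-\eps_0|\le\max(2\pi,\vartheta_*+\pi)$. Since $\int G=\frac12$, we conclude that $\vartheta_*\le\pi$ and $|\eps_1-\eps_0|\le2\pi$.

On the subset of $[-\La',\La']$ where $|\eps_0|\le\pi/2$ we have $|\eps_1-\eps_0|\le3\pi/2$. By \eqref{density}, a part of this subset of measure at least $c$ lies within bounded distance of any given $x\in[\la_1,\la_n]$. Hence $|\vartheta(x)|\le\pi-c$. The same bound holds at the points $\mu_k$, which satisfy $|\mu_k|\le\La+C$. Thus $z_0(\mu_k)=\pi(2k-n)-\vartheta(\mu_k)$ lies between $z_0(\la_k)+c$ and $z_0(\la_{k+1})-c$. By Proposition~\ref{prop-roots}(ii) and \eqref{density}, this proves the interlacing and the estimate of the gaps.

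For \eqref{shift}, we split the convolutions $G*\eps_s$ and $G'*\eps_s$ at $\pm\La$. The exterior part is bounded by \eqref{G}, and the interior part by Lemma~\ref{lem-sum} and \eqref{G}.
\end{proof}

By interlacing, the ratio of the two $Q$-functions has the form
\begin{equation}\label{m}
  m(u)=\frac{Q_0(u)}{Q_1(u)}=u+\text{const}-\sum_{k=1}^{n-1}\frac{v_k}{u-\mu_k},\qquad v_k>0,
\end{equation}
with a real constant, and it maps the upper half-plane to itself. For real $x$, the relation $\arg(x+i)=\frac\pi2-\arctan x$ gives $\arg m(x+i)=\frac12(\pi-\vartheta(x))$. Therefore
\begin{equation}\label{h}
  h(x):=\Im m(x+i)=1+\pi\sum_{k=1}^{n-1}v_kK(x-\mu_k)=|m(x+i)|\cos\frac{\vartheta(x)}2 .
\end{equation}

\begin{lemma}\label{lem-h}
For $x\in[\la_1,\la_n]$ we have $h(x)^2\asymp\La\,\big(1+|\La-|x||\big)$.
\end{lemma}

\begin{proof}
The function $\chi=\cN_0-\cN_1-\frac12(\mathbf 1_{(\La,\infty)}-\mathbf 1_{(-\infty,-\La)})$ is bounded by $1$ and vanishes outside $[-\La-C,\La+C]$. An integration by parts gives
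\[
  \ln|m(x+i)|-\frac12\ln\big|(x+i)^2-\La^2\big|=\int\chi(y)\,\frac{x-y}{1+(x-y)^2}\,dy .
\]
On $[-\La,\La]$ we have $2\pi\chi=\eps_1-\eps_0-\vartheta$. The contributions of $\eps_0$ and $\eps_1$ are bounded by Lemma~\ref{lem-sum}. That of $\vartheta$ is bounded by \eqref{shift} and the Cauchy--Schwarz inequality. Finally, $\cos(\vartheta/2)\ge c$ in \eqref{h}.
\end{proof}

\subsection{The ratio of the two eigenvalues}

From \eqref{TQ},
\begin{equation}\label{tau}
  \tau(u):=\Big|\frac{t_1(u)}{t_0(u)}\Big|=\Big|\frac{m(u)}{m(u-i)}\Big|\,\Big|\frac{1+\fa_1(u)}{1+\fa_0(u)}\Big| .
\end{equation}
Since $\fa_1/\fa_0=-e^{i\vartheta}$ and $|\fa_s'|=|z_s'|$ on the real line, the values at the roots are
\begin{equation}\label{tau-roots}
  \tau(\mu_k)=\frac{v_k\,z_1'(\mu_k)}{2h(\mu_k)},\qquad
  \tau(\la_j)=\frac{2\,m'(\la_j)\cos(\vartheta(\la_j)/2)}{z_0'(\la_j)\,|m(\la_j+i)|}.
\end{equation}

\begin{proposition}\label{prop-tau}
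For $-\La'\le x\le\La'$ we have $|\ln\tau(x)|+|(\ln\tau)'(x)|\le C\varrho(x)$. In particular,
\begin{equation}\label{gap}
    |\ln\tau(0)|\le C/N .
\end{equation}
Moreover $\tau\asymp1$ at all the roots $\la_j$ and $\mu_k$.
\end{proposition}

\begin{proof}
Let $u=x+iy$ with $|x|\le\La'+2$ and $0\le y<\frac12$. Equation \eqref{NLIE} continues analytically to such $u$. The imaginary part of its first term is $N\operatorname{artanh}(\sin\pi y/\cosh\pi x)\ge 2y/\varrho(x)$, and that of the second term is $O(y)$. If $C_0$ is large enough, we get
\begin{equation}\label{a-small}
   |\fa_s(x+iy)|\le e^{-y/\varrho(x)}\le e^{-y},\qquad |x|\le\La'+2,\quad 0\le y\le\tfrac12 .
\end{equation}
On the real segment, the zeros of $1+\fa_s$ are simple and coincide with those of $Q_s$. As $t_s$ is a real polynomial, it follows that it has no zero in the rectangle $|x|\le\La'+2$, $|y|\le\frac12$. Thus $\ln\tau$ is harmonic there, and even in $y$.

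The Schwarz--Pick lemma gives $|m'/m|\le1/\Im u$ in the upper half-plane, and $|m(u-i)|=|m(x+i(1-y))|$. So \eqref{tau} and \eqref{a-small} yield $|\ln\tau(u)|\le C+2\ln(1/|y|)$. Averaging over discs of radius $\frac14$ when $|y|\le\frac14$, we find that $|\ln\tau|\le C$ in the rectangle $|x|\le X:=\La'+1$, $|y|\le\frac12$. On its horizontal sides the first factor in \eqref{tau} equals $1$, so that $|\ln\tau|\le Ce^{-1/(2\varrho)}\le C\varrho^2$.

The harmonic function $\beta(u)=\Re(e^{\pi u}-\frac12e^{2\pi u})$ satisfies $\frac12e^{2\pi x}\le\beta(u)\le\frac32e^{\pi x}$ for $x\le0$, $|y|\le\frac12$. By the maximum principle,
\[
   |\ln\tau(u)|\le C\big(\beta(u-X)+\beta(-u-X)\big)\le C\varrho(x)
\]
in the rectangle. The bound on the derivative is the interior gradient estimate for harmonic functions.

It remains to consider the outer roots. There $z_s'\asymp1$, and the neighboring gaps are of order $1$. With $f(x)=\frac12\ln\frac{x^2}{1+x^2}$,
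\[
  \ln\frac{v_k}{|m(\mu_k+i)|}=\sum_jf(\mu_k-\la_j)-\sum_{l\ne k}f(\mu_k-\mu_l).
\]
On each side of $\mu_k$ the terms alternate in sign and decrease in modulus, so the sum is bounded. The same holds for $\ln(m'(\la_j)/|m(\la_j+i)|)$. We conclude by \eqref{tau-roots} and \eqref{h}.
\end{proof}

\section{The form factor of the lowest triplet}\label{sec-ff}

\subsection{A positive determinant representation}

For a finite positive measure $\omega$ of compact support, let $K_\omega$ be the operator with kernel $K(x-y)$ on $L^2(\omega)$, and let $\cD_\pm(\omega)=\det(1\pm K_\omega)$. We set
\begin{equation}\label{nu}
  \Phi=\frac{\cos(\vartheta/2)}{\tau},\qquad
  \nu=\tau\,\nu_1=\sum_{k=1}^{n-1}\frac{\pi v_k}{h(\mu_k)}\,\delta_{\mu_k},
\end{equation}
where the last equality is \eqref{tau-roots}.

\begin{identity}\label{id-ff}
The form factor is given by
\begin{equation}\label{ff}
   F_N^2=2\,\frac{\cD_-(\nu)^2}{\cD_+(\nu_0)\,\cD_+(\nu_1)}\ \frac{\prod_{k=1}^{n-1}\Phi(\mu_k)}{\prod_{j=1}^{n}\Phi(\la_j)} .
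\end{equation}
\end{identity}

\begin{proof}
Summing the equations \eqref{logBethe} shows that the numbers $\arctan2\la_j$ add up to zero, and likewise for the $\mu_k$. Hence $t_s(i/2)=i^NQ_s(-i/2)/Q_s(i/2)=(-1)^s$. By \eqref{inverse}, the unnormalized form factor is therefore, up to a phase, the scalar product \eqref{Slavnov} with $(u_1,\dots,u_n)=(\mu_1,\dots,\mu_{n-1},i/2)$.

For $g(u)=\sum_jc_j/(u-\la_j)$, let
\begin{align*}
 (\mathcal Lg)(u)=\sum_jc_j\frac{\partial t_0(u)}{\partial\la_j}
 ={}&a(u)\frac{Q_0(u-i)}{Q_0(u)}\big(g(u)-g(u-i)\big)\\
 &+d(u)\frac{Q_0(u+i)}{Q_0(u)}\big(g(u)-g(u+i)\big).
\end{align*}
The ratio of determinants in \eqref{Slavnov} is the determinant of the linear map $(g(u_k))_k\mapsto((\mathcal Lg)(u_k))_k$. Write $g_k=g(\mu_k)$ and $w_k(u)=m(u)(g_k-g(u))$. The Bethe equation for $\mu_k$ gives
\[
  (\mathcal Lg)(\mu_k)=\frac{a(\mu_k)Q_1(\mu_k-i)}{Q_0(\mu_k)}\,\big(w_k(\mu_k-i)-w_k(\mu_k+i)\big).
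\]
The poles of $g$ are zeros of $m$, so that $w_k(u)=g_ku+\text{const}-\sum_lv_l(g_k-g_l)/(u-\mu_l)$. Therefore
\begin{equation}\label{Laplacian}
  w_k(\mu_k-i)-w_k(\mu_k+i)=-2i\Big[g_k+\pi\sum_{l=1}^{n-1}v_l\,K(\mu_k-\mu_l)\,(g_k-g_l)\Big].
\end{equation}
This does not involve $g(u_n)$, so the map is block triangular. By \eqref{h} and \eqref{nu}, the operator in the bracket has determinant $\cD_-(\nu)\prod_kh(\mu_k)$. The last diagonal entry is found from $g=1/m$, which vanishes at all the $\mu_k$ and satisfies $\mathcal Lg=(t_0-t_1)g$. It equals $t_0(i/2)-t_1(i/2)=2$. The modulus of the scalar product is thus
\[
  2\,\cD_-(\nu)\,\prod_j|a(\la_j)|\ \prod_k\frac{2h(\mu_k)\,|a(\mu_k)Q_1(\mu_k+i)|}{|Q_0(\mu_k)|}.
\]

The determinant in \eqref{Gaudin} is $\cD_+(\nu_s)$ times the product of the values of $z_s'$ at the roots. We divide the square of the scalar product by the two squared norms, and use $\prod_k|Q_0(\mu_k+w)|=\prod_j|Q_1(\la_j+w)|$ for $w=0,i$. This gives
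\[
  F_N^2=\frac{4\,\cD_-(\nu)^2}{\cD_+(\nu_0)\cD_+(\nu_1)}\,
  \prod_{k=1}^{n-1}\frac{4h(\mu_k)^2}{v_k\,z_1'(\mu_k)\,|m(\mu_k+i)|}\,
  \prod_{j=1}^n\frac{m'(\la_j)}{z_0'(\la_j)\,|m(\la_j+i)|}.
\]
By \eqref{tau-roots} and \eqref{h}, the factors of the two products are $2\Phi(\mu_k)$ and $1/(2\Phi(\la_j))$.
\end{proof}

\begin{rem}
The identity can be checked by hand for $N=4$, where $\la_{1,2}=\mp1/\sqrt{12}$ and $\mu_1=0$. One finds $\cD_-(\nu)=\frac{12}{13}$, $\cD_+(\nu_0)=\frac{432}{289}$, $\cD_+(\nu_1)=\frac87$, $\Phi(\mu_1)=\frac{13}7$ and $\Phi(\la_1)\Phi(\la_2)=\frac{289}{52}$. This gives the correct value $F_4^2=\frac13$.
\end{rem}

\subsection{Some determinant estimates}

We now replace the three discrete measures in \eqref{ff} by $\nu_\La$. Some care is needed for $\cD_-$, because the norm of $K_{\nu_\La}$ tends to $1$.

Let $p_x=p(\cdot-x)\in L^2(\RR)$, so that $\moy{p_x,p_y}=K(x-y)$. Define $V:L^2(\omega)\to L^2(\RR)$ by $Vf=\int f(x)\,p_x\,d\omega(x)$. Then $K_\omega=V^*V$ has the same non-zero eigenvalues as
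\[
  \mathsf A_\omega=VV^*=\int\ket{p_x}\bra{p_x}\,d\omega(x),
\]
which acts on a fixed space and is linear in $\omega$. When $1\pm\mathsf A_\omega>0$ we set
\[
  \Gamma^\pm_\omega(x)=\moy{p_x,(1\pm\mathsf A_\omega)^{-1}p_x}.
\]
For two such measures, the concavity of $\ln\det$ on positive operators gives
\begin{equation}\label{concave}
   \ln\cD_\pm(\omega)-\ln\cD_\pm(\omega')\le\pm\int\Gamma^\pm_{\omega'}\,d(\omega-\omega').
\end{equation}

\begin{lemma}\label{lem-WH}
We have $K_{\nu_\La}<1$ and $\Gamma^-_{\nu_\La}(\pm\La)\le\pi/6$. For $\La\ge1$,
\begin{equation}
   \cD_-(\nu_\La)\asymp\La^{1/4}e^{-\pi\La/3},\qquad \cD_+(\nu_\La)\asymp e^{\pi\La/6}.
\end{equation}
\end{lemma}

This is proved in Appendix~\ref{app-WH}. The next lemma shows that the outer roots, whose positions we know only roughly, cannot make the resolvent large at the ends of the interval.

\begin{lemma}\label{lem-edge}
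We have $K_\nu<1$ and $\Gamma_\nu^-(\pm\La)\le C$.
\end{lemma}

\begin{proof}
Equation \eqref{h} says that $h=1+K_\nu h$. For real $f=hg$ and $d\tilde\nu=h\,d\nu$, it implies
\[
 \mathcal E:=\moy{f,(1-K_\nu)f}_{L^2(\nu)}=\int g^2\,d\tilde\nu+\frac12\iint K(x-y)\big(g(x)-g(y)\big)^2\,d\tilde\nu(x)\,d\tilde\nu(y).
\]
Hence $K_\nu<1$.

The mass of $\nu$ at $\mu_k$ is of order $\varrho(\mu_k)$, as is the spacing of the roots. So there is a constant $\ell_0$ such that $\nu(J)\asymp|J|$ for all intervals $J\subset[\mu_1,\mu_{n-1}]$ of length $|J|\ge\ell_0$. Going to the left from $\mu_{n-1}$, take adjacent intervals $J_0,J_1,\dots,J_{k_*}$ of lengths $2^k\ell_0$, with $k_*$ the last index for which $J_{k_*}\subset\RR_+$. Then $2^{k_*}\asymp\La$, and Lemma~\ref{lem-h} gives $\tilde\nu(J_k)\asymp\La^{1/2}\,2^{3k/2}$.

Let $\bar g_k$ be the $\tilde\nu$-average of $g$ on $J_k$. Since $K(x-y)\ge c\,4^{-k}$ on $J_k\times J_{k+1}$, Jensen's inequality gives
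\[
  (\bar g_k-\bar g_{k+1})^2\le\frac{C\,4^k\,\mathcal E}{\tilde\nu(J_k)\,\tilde\nu(J_{k+1})}\le\frac{C\,\mathcal E}{2^k\La},
  \qquad \bar g_{k_*}^2\le\frac{\mathcal E}{\tilde\nu(J_{k_*})}\le\frac{C\,\mathcal E}{\La^2}.
\]
Summing the square roots we get $\bar g_0^2\le C\mathcal E/\La$, that is $(\int_{J_0}f\,d\nu)^2\le C\mathcal E$. As $f$ is arbitrary, $\moy{\mathbf 1_{J_0},(1-K_\nu)^{-1}\mathbf 1_{J_0}}\le C$.

Finally, $p_\La\le C\,V\mathbf 1_{J_0}$ pointwise, and $(1-\mathsf A_\nu)^{-1}=\sum_k\mathsf A_\nu^k$ preserves positive functions. Thus
\[
   \Gamma^-_\nu(\La)\le C\moy{\mathbf 1_{J_0},K_\nu(1-K_\nu)^{-1}\mathbf 1_{J_0}}\le C .
\]
The point $-\La$ is treated in the same way.
\end{proof}

\subsection{The form factor in the thermodynamic limit}

\begin{theorem}\label{th-ff}
For large even $N$,
\begin{equation}
   \big|\bra{\psi_0}\sigma_1^-\ket{\psi_1}\big|^2\asymp\frac{\sqrt{\ln N}}{N}.
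\end{equation}
\end{theorem}

\begin{proof}
By Propositions~\ref{prop-interlace} and~\ref{prop-tau}, $\Phi\asymp1$ at every root, and the total variation of $\ln\Phi$ on $[-\La',\La']$ is bounded. Since the intervals $[\la_k,\mu_k]$ are disjoint, the last ratio in \eqref{ff} is of order $1$.

The second estimate in \eqref{sum} also holds with $\nu$ in place of $\nu_s$. Indeed, by Proposition~\ref{prop-tau} and \eqref{density},
\[
   \Big|\int f\,d(\nu-\nu_1)\Big|\le C\sum_k\varrho(\mu_k)^2|f(\mu_k)|\le C\|f\|_\La .
\]
For any $\omega$, the function $\Gamma_\omega^+$ and its derivative are bounded by an absolute constant, since $0\le(1+\mathsf A_\omega)^{-1}\le1$. For $\Gamma^-_\omega$ we use the pointwise bounds $|\partial_xp_x|\le2p_x$ and $p_x\le C(1+|x-x'|)^2p_{x'}$. As $(1-\mathsf A_\omega)^{-1}$ preserves positive functions, they give
\[
  |(\Gamma^-_\omega)'|\le4\,\Gamma_\omega^-,\qquad \Gamma^-_\omega(x)\le C(1+|x-x'|)^4\,\Gamma^-_\omega(x').
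\]
Taking $x'=\pm\La$ and using Lemmas~\ref{lem-WH} and~\ref{lem-edge}, we get $\|\Gamma^-_\omega\|_\La\le C$ for $\omega=\nu$ and $\omega=\nu_\La$.

We can now apply \eqref{concave} in both directions. It shows that $\cD_+(\nu_s)\asymp\cD_+(\nu_\La)$ and $\cD_-(\nu)\asymp\cD_-(\nu_\La)$. Identity~\ref{id-ff} and Lemma~\ref{lem-WH} give $F_N^2\asymp\La^{1/2}e^{-\pi\La}$.
\end{proof}

\section{Long-distance behavior of the correlation functions}\label{sec-corr}

\subsection{Loop representation}

We recall the representation of \cite{BaxKW76,AizN94} in the form that we need. Let $\mathsf S=i\sigma^y$ and $W=\frac12(P+P^{t_0})$, where $t_0$ is the transposition in the first factor. In analogy with \eqref{Rplus},
\[
   -iR_{0l}(-i/2)=\mathsf S_0\,W_{0l}\,\mathsf S_l^{-1}=\mathsf S_l\,W_{0l}\,\mathsf S_0^{-1}.
\]
Let $\mathsf U=\prod_{l\text{ odd}}\mathsf S_l$, so that $\mathsf U^{-1}\sigma^z_j\mathsf U=(-1)^j\sigma^z_j$. Using the two expressions alternately, we get
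\begin{equation}\label{loopT}
\begin{aligned}
  \mathsf U^{-1}\,\cT(0)^2\,\mathsf U&=\big(\tr_0[W_{0N}\cdots W_{01}]\big)^2,\\
  \mathsf U^{-1}\,\cT^{\rm op}(0)\,\mathsf U&=(-1)^N\tr_0[W_{0N}\cdots W_{01}W_{01}\cdots W_{0N}].
\end{aligned}
\end{equation}
We draw each $W$ as a unit square, called a tile. Its two terms are the two ways of joining the midpoints of the sides by two disjoint arcs, and each arc identifies the spin indices at its ends. The powers of the operators \eqref{loopT} then describe loops of weight $2$. For the periodic chain they live on the cylinder $(\RR/N\mathbb Z)\times\RR$. For the open chain they live on the strip $[0,N]\times\RR$, with rows $2k-1$ and $2k$ joined by an arc at each boundary.

We close the picture at even heights $\pm T_0$ by the product of singlets on the sites $(1,2),(3,4),\dots$, that is, by arcs between neighbors. If $N$ is odd we put a spin up at site $N$, which creates one long line from bottom to top. After the sign change $Z$ this vector is non-negative up to an overall sign, so it overlaps with the dominant eigenvector. By Section~\ref{sec-pos}, the law of the tiles therefore has a limit $\PP$ as $T_0\to\infty$. It is invariant under vertical translation by $2$ and under reflection in the horizontal axis. At fixed $N$, each row has conditional probability bounded below of being crossed by no closed loop. So the probabilities of the connection events below converge as well.

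Let $e_{j,T}=(j-\frac12,T)$, and write $e\sim e'$ if the two points are on the same loop or line. Each closed loop carries an independent uniform spin. Hence, in the states $\psi_0$ and $\psi^{\rm op}$,
\begin{equation}\label{loop2}
   (-1)^r\moy{\sigma^z_j\sigma^z_{j+r}}=\PP(e_{j,0}\sim e_{j+r,0}),
\end{equation}
and, in the state $\psi^{\rm op}$ with $N$ odd,
\begin{equation}\label{loop1}
   (-1)^{j-1}\moy{\sigma_j^z}=\PP(e_{j,0}\text{ is on the long line}).
\end{equation}
On the cylinder, for even $T$, rotation invariance gives
\[
  \mathsf g(T):=\PP(e_{1,0}\sim e_{1,T})=2\,\bra{\psi_0}\sigma_1^-\big(\cT(0)/t_0(0)\big)^T\sigma_1^+\ket{\psi_0}.
\]
The operator $\cT(0)$ is self-adjoint, and $\psi_1$ is its dominant eigenvector in the sector of $\sigma_1^+\psi_0$. Therefore
\begin{equation}\label{spectral}
   \mathsf g(T)\ge2F_N^2\,\tau(0)^T,\qquad \lim_{T\to\infty}\mathsf g(T)\,\tau(0)^{-T}=2F_N^2 .
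\end{equation}

Color the corner $(x,y)$ black if $x+y$ is even, and white otherwise. A tile is open if its arcs avoid its black diagonal, and closed if they avoid its white diagonal. Black paths use the black diagonals of open tiles, and white paths use the white diagonals of closed tiles. By Euler's formula, the black edges form a random-cluster model with $q=4$ at its self-dual point. Conditionally on all other tiles, the law in a finite set $V$ of tiles is a random-cluster measure with some boundary condition, that is, some wiring of the boundary vertices. We write $\phi^0_V$ for the measure with free boundary condition and $\phi$ for the unique measure in the plane \cite{DumST17}. We use the following known facts.
\begin{itemize}
\item[(a)] The measures satisfy the FKG inequality and increase stochastically with the wiring. The two colors play symmetric roles \cite{Gri06}.
\item[(b)] For every $\alpha$ there is $c_\alpha>0$ such that a rectangle of size $\alpha L\times L$ is crossed lengthwise by a black path with probability at least $c_\alpha$, for any boundary condition at distance $L$ from it \cite{DumST17}.
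\end{itemize}
Two standard consequences hold for any boundary condition. A black path follows the middle of a corridor of bounded aspect ratio with probability bounded below. An annulus of radii $r<r'$ contains a black circuit around its center with probability at least $1-C(r/r')^c$.

\subsection{Separation and gluing of loops}

The arguments of this subsection are versions of Kesten's separation of arms \cite{Kes87} and of the explorations used in \cite{DumM22}. We give the proofs because we need them on the cylinder as well. Here $\PP$ may also be $\phi$.

A \emph{cap} of size $L$ for a point $e$ is one of the following sets $\Omega$ of tiles:
\begin{itemize}
\item the square $\Omega_L(e)$ of side $2L$, centered at the black end of the side containing $e$;
\item on the cylinder with $N=10L$, a half-cylinder which contains $e$ at distance at least $L$ from its boundary.
\end{itemize}
Let $\Omega^+$ be the cap enlarged by $L$. We always assume that it fits in the lattice. Let $\Omega^0$ be the finite set of tiles of $\Omega$ within distance $L$ of $\partial\Omega$.

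We first recall the mixing property \cite{DumST17,DumM22}:
\begin{itemize}
\item[(c)] For an event $\cA$ depending on $\Omega$, a change of boundary condition outside $\Omega^+$ changes the probability of $\cA$ by at most a constant factor.
\end{itemize}
The usual proof applies to both kinds of caps, at finite $T_0$. Let $\phi^\xi$ and $\phi^1$ be the measures on $\Omega^+$ with arbitrary and with wired boundary condition. Couple them monotonically, revealing the tiles from outside up to the outermost black circuit of the smaller configuration in $\Omega^+\setminus\Omega$. If there is such a circuit, the configurations can be taken equal inside it. So $\phi^1(\cA)\ge\phi^\xi(\cA,\text{ black circuit})\ge c\,\phi^\xi(\cA)$ by (b). The outermost white circuit of the larger configuration gives in the same way $\phi^\xi(\cA)\ge c\,\phi^1(\cA)$.

Let $\cA(\Omega)$ be the event that the loop through $e$ reaches $\partial\Omega$. On this event, follow the loop from $e$ in both directions until it first hits $\partial\Omega$. The resulting curve $\gamma$ is determined by the tiles that it visits. It cuts $\Omega$ into a black side and a white side, named after the corners adjacent to $\gamma$. Correspondingly, it cuts $\partial\Omega$ into two arcs $I^\bullet$ and $I^\circ$. The black ends of the sides crossed by $\gamma$ form a set $\gamma^\bullet$, which is connected by black edges of visited tiles. We define $\gamma^\circ$ in the same way. Let $\cA_\theta(\Omega)\subset\cA(\Omega)$ be the event that both arcs have length at least $\theta L$.

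Fix $\gamma$. Let $U$ be the set of unvisited tiles of $\Omega^0$ on the black side. Let $V$ be a finite set of tiles outside $\Omega$ which touches $\partial\Omega$ only in $I^\bullet$. Then:
\begin{itemize}
\item[(d)] Given $\gamma$ and all the tiles outside $U\cup V$, the law in $U\cup V$ dominates the restriction of $\phi^0_{\Omega^0\cup V}$.
\end{itemize}
Indeed, a black corner shared by $U\cup V$ and $\Omega^0\setminus U$ is on the black side, and therefore belongs to a visited tile. If this tile is open, both its black corners are in $\gamma^\bullet$. If it is closed, each of its black corners is either in $\gamma^\bullet$ or on the white side. So all the shared corners are wired through $\gamma^\bullet$. Under $\phi^0_{\Omega^0\cup V}$, conditioning on $\Omega^0\setminus U$ can wire only these corners, and (d) follows from (a).

\begin{lemma}\label{lem-sep}
For large $L$ and all $\theta>0$,
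\[
  \PP(\cA(\Omega^+))\le\PP(\cA_\theta(\Omega))+C\theta^c\,\PP(\cA(\Omega)).
\]
\end{lemma}

\begin{proof}
We may assume that $\theta$ is small. Condition on a curve $\gamma$ for which one arc, say $I^\circ$, is shorter than $\theta L$; this requires $\theta L>1$. Consider the annulus of radii $\theta L+2$ and $L/2$ around a point $x\in I^\circ$, and let $V$ be the set of its tiles outside $\Omega$. Modify the configuration by declaring all tiles of $\Omega^0\setminus U$ open. By (d), with conditional probability at least $1-C\theta^c$, the modified configuration has a black circuit around $x$ in the annulus.

Suppose that this happens, and that a white path of the true configuration leads from $\gamma^\circ$ to a point outside $\Omega$ at distance more than $L/2$ from $x$. The path cannot cross $\gamma$, so its last vertex on the white side of $\Omega$ lies in $I^\circ$. After this vertex it must cross the circuit, which is possible only in a closed tile of $\Omega^0\setminus U$. But the white diagonal of such a tile lies on the white side, a contradiction. The white cluster along which the loop runs therefore stays within distance $L/2$ of $\Omega$, and $\cA(\Omega^+)$ does not occur.
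\end{proof}

\begin{lemma}\label{lem-glue}
Let $\Omega,\Omega'$ be caps of size $L$ for $e,e'$, at a distance between $2L$ and $20L$. Suppose that they are either a square and a half-cylinder, or two squares at the same height such that the convex hull of $\Omega^+\cup\Omega'^+$ fits in the lattice. Then, for $L\ge L_\theta$,
\[
   \PP(e\sim e')\ge c_\theta\,\PP(\cA_\theta(\Omega))\,\PP(\cA_\theta(\Omega')),
\]
where $L_\theta$ and $c_\theta>0$ depend only on $\theta$.
\end{lemma}

\begin{proof}
By (c), it suffices to bound from below the probability of $e\sim e'$ given two curves $\gamma,\gamma'$ which realize the two events. Outside the caps we can draw two disjoint corridors of width $c_\theta L$ and length at most $CL$. The first one, $V$, joins the middles of $I^\bullet$ and $I'^\bullet$. The second one joins the middles of $I^\circ$ and $I'^\circ$. They touch the caps nowhere else.

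Under $\phi^0_{\Omega^0\cup V\cup\Omega'^0}$, the following has probability at least $c_\theta$ by (a) and (b): a black circuit in $\Omega^0$ separates $e$ from $\partial\Omega$, a black circuit in $\Omega'^0$ separates $e'$ from $\partial\Omega'$, and a black path joins them. These circuits meet the fixed curves $\gamma$ and $\gamma'$, so they contain tiles of $\Omega^0\setminus U$ and $\Omega'^0\setminus U'$. Hence there is a black path from $\gamma^\bullet$ to $\gamma'^\bullet$ within $U\cup V\cup U'$. This last event is increasing. By (d), whose proof applies to both caps at once, its conditional probability under $\PP$ is at least $c_\theta$.

We now condition also on $U\cup V\cup U'$ and repeat the argument with the other color. With probability at least $c_\theta$ we get a white path from $\gamma^\circ$ to $\gamma'^\circ$. The points $e$ and $e'$ then separate the same black cluster from the same white cluster, so by planarity they are on the same loop.
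\end{proof}

\subsection{From the form factor to the correlation functions}

We set
\[
  \pi_2(L)=\phi\big(\cA(\Omega_L(e))\big),\qquad \pi_2^\theta(L)=\phi\big(\cA_\theta(\Omega_L(e))\big),\qquad
  \varpi(L)=\frac{(\ln L)^{1/4}}{\sqrt L}.
\]
By (c), the probabilities of the same events under $\PP$ are comparable to $\pi_2(L)$ and $\pi_2^\theta(L)$.

\begin{proposition}\label{prop-arm}
There is $\theta>0$ such that $\pi_2^\theta(L)\asymp\pi_2(L)\asymp\varpi(L)$ for large $L$.
\end{proposition}

\begin{proof}
Since $\pi_2$ is decreasing, it suffices to estimate it when $L$ is a large power of $2$. We work on the cylinder with $N=10L$. By Theorem~\ref{th-ff} and \eqref{gap}, $F_N\asymp\varpi(L)$ and $\tau(0)^L\asymp1$.

A loop through $e_{1,0}$ and $e_{1,N}$ leaves the squares of size $L$ around both points. So \eqref{spectral} and (c) give $cF_N^2\le\mathsf g(N)\le C\pi_2(L)^2$, which is the lower bound.

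For the upper bound, let $T$ be a positive multiple of $L$. Let $\Theta_T$ be the half-cylinder above height $0$, seen as a cap for $e_{1,T}$, and let $\mathsf q(T)=\PP(\cA(\Theta_T))$. A loop through $e_{1,T}$ and $e_{1,-T-L}$ reaches height $0$ from the first point and height $-L$ from the second. By (c) and the symmetries of $\PP$, we get $\mathsf g(2T+L)\le C\mathsf q(T)^2$. With \eqref{spectral} this gives
\begin{equation}\label{qT}
   \mathsf q(T)\ge c\,F_N\,\tau(0)^T .
\end{equation}
Let $c_1>0$ be an absolute constant such that $\tau(0)^L\ge2c_1$. By \eqref{qT}, there are infinitely many $T$ for which $\mathsf q(T+L)\ge c_1\mathsf q(T)$. Fix $\theta$ so small that the factor $C\theta^c$ in Lemma~\ref{lem-sep} is at most $\frac12\min(1,c_1)$. As $\PP(\cA(\Theta_T^+))=\mathsf q(T+L)$, that lemma gives $\PP(\cA_\theta(\Theta_T))\ge\frac12c_1\mathsf q(T)$ for these $T$. We now apply Lemma~\ref{lem-glue} to $\Theta_T$ and $\Omega_L(e_{1,-4L})$:
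\[
   \mathsf g(T+4L)\ge c\,\pi_2^\theta(L)\,F_N\,\tau(0)^T .
\]
Letting $T\to\infty$ along this sequence and using the limit in \eqref{spectral}, we obtain $\pi_2^\theta(L)\le CF_N$. Lemma~\ref{lem-sep} in the plane then yields
\[
   \pi_2(2L)\le C\varpi(L)+\tfrac12\,\pi_2(L).
\]
Since $\varpi(2L)\ge\varpi(L)/\sqrt2$, induction shows that $\pi_2(L)\le C\varpi(L)$.

We now know that $\pi_2(2L)\asymp\pi_2(L)$ for all large $L$. After decreasing $\theta$, Lemma~\ref{lem-sep} gives $\pi_2^\theta(L)\ge\pi_2(2L)-C\theta^c\pi_2(L)\ge c\,\varpi(L)$.
\end{proof}

\begin{theorem}\label{th-main}
There are absolute constants $0<c<C<\infty$ such that, for all $r\ge1$,
\begin{equation}\label{main}
   c\,\frac{\sqrt{\ln(1+r)}}{r}\ \le\ (-1)^r\moy{\sigma^z_j\,\sigma^z_{j+r}}\ \le\ C\,\frac{\sqrt{\ln(1+r)}}{r}
\end{equation}
in each of the following states:
\begin{enumerate}
\item[(i)] the ground state of the periodic chain of even length $N\ge2r$, and its limit as $N\to\infty$;
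\item[(ii)] the ground state $\psi^{\rm op}$ of the open chain, provided that $r\le j\le N-2r$.
\end{enumerate}
Moreover, let $0<\kappa<\frac12$. For large odd $N$ and $\kappa N\le j\le(1-\kappa)N$,
\begin{equation}\label{profile}
   (-1)^{j-1}\bra{\psi^{\rm op}}\sigma_j^z\ket{\psi^{\rm op}}\asymp\frac{(\ln N)^{1/4}}{\sqrt N},
\end{equation}
with constants depending only on $\kappa$.
\end{theorem}

\begin{proof}
We use \eqref{loop2}. For bounded $r$, the event $e_{j,0}\sim e_{j+r,0}$ can be forced by fixing $2r$ tiles, which join consecutive points alternately above and below the axis. Its probability is then bounded below. For large $r$, let $L=\lfloor r/10\rfloor$ and consider the squares of size $L$ around the two points. A loop through both points leaves both squares. By (c) and Lemma~\ref{lem-glue},
\[
   c\,\pi_2^\theta(L)^2\le\PP(e_{j,0}\sim e_{j+r,0})\le C\,\pi_2(L)^2,
\]
and \eqref{main} follows from Proposition~\ref{prop-arm}. As $N\to\infty$, the measure on the cylinder converges locally to $\phi$, under which all loops are finite. So the limit in (i) exists.

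For \eqref{profile} we use \eqref{loop1}, with $L=\lfloor\kappa N/10\rfloor$ and $\Omega=\Omega_L(e_{j,0})$. The upper bound follows from $\PP(\cA(\Omega))\le C\pi_2(L)$. For the lower bound, note that the boundary arcs wire together the black corners of the left boundary and, $N$ being odd, the white corners of the right boundary. The long line separates the two corresponding clusters. Condition on a curve $\gamma$ which realizes $\cA_\theta(\Omega)$. Draw disjoint corridors of width $cL$ and length at most $CN$, from $I^\bullet$ to the left boundary and from $I^\circ$ to the right boundary. Because of the wiring, the comparison (d) remains true if the first corridor is prolonged beyond the boundary in the reference measure $\phi^0$. As in Lemma~\ref{lem-glue}, $\gamma^\bullet$ is then joined to the left boundary with probability at least $c_\kappa$. Given this, $\gamma^\circ$ is joined to the right boundary with probability at least $c_\kappa$. On these two events $e_{j,0}$ is on the long line, which gives the lower bound $c_\kappa\pi_2^\theta(L)$.
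\end{proof}

Summing \eqref{main} over $r$ gives the size of the antiferromagnetic peak of the static structure factor.

\begin{corollary}
In the ground state of the periodic chain of even length $N$,
\[
   \frac1N\Big\langle\Big(\sum_{j=1}^N(-1)^j\sigma_j^z\Big)^2\Big\rangle\asymp(\ln N)^{3/2}.
\]
\end{corollary}

\begin{rem}
The loop through $e$ is large exactly when both clusters adjacent to $e$ are large. Up to a change of $L$ by a constant factor, $\pi_2(L)$ is thus the two-arm probability of the critical random-cluster model with $q=4$. Proposition~\ref{prop-arm} sharpens the estimate $L^{-1/2+o(1)}$ of \cite{Che26} to $L^{-1/2}(\ln L)^{1/4}$, up to constants.
\end{rem}

\appendix

\section{Proof of Proposition~\ref{prop-roots}}\label{app-roots}

We use a continuity argument in the spirit of \cite{YanY66}, but we vary the inhomogeneities instead of the anisotropy. In this appendix $N$ is fixed, and the constants may depend on it. Note that $M\ge2$. For $0<b\le\frac12$, take $y_{2k-1}=-y_{2k}=\frac12-b$ for $k\le M$, and $y_l=0$ for the remaining $2s$ sites. The homogeneous chain corresponds to $b=\frac12$. We still have $\fa=(-1)^Me^{iz}$, now with
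\[
  z(x)=2M\Big(\arctan\frac xb+\arctan\frac x{1-b}\Big)+4s\arctan2x-2\sum_{j=1}^M\arctan(x-\la_j).
\]
A Fourier transformation shows that \eqref{NLIE} becomes
\[
  z=z^\infty+G*\eps,\qquad z^\infty(x)=2M\arctan\frac{\sinh\pi x}{\sin\pi b}+2s\arctan\sinh\pi x .
\]
We put $Y=\pi n-|z^\infty|$. The function $z^\infty$ is a sum of $N$ terms $f(x)=\arctan(\sinh(\pi x)/\alpha)$ with $0<\alpha\le1$. Each satisfies
\[
   f'=\frac{\pi\alpha\cosh\pi x}{\sinh^2\pi x+\alpha^2}\ge\pi\cos f\ge2\Big(\frac\pi2-|f|\Big).
\]
Hence $(z^\infty)'\ge2Y$.

\paragraph{An a priori bound.}
Consider an ordered solution of \eqref{logBethe}, and suppose that $E:=\sup|\eps|\le\frac54E_s$. By \eqref{G}, both $G*\eps$ and its derivative are bounded by $E/2$. On the set where $|z|\le\pi(M-1)$ we therefore have
\begin{equation}\label{boot}
   Y\ge E_s-\tfrac12E,\qquad z'\ge2Y-\tfrac12E\ge2E_s-\tfrac32E>0 .
\end{equation}
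So $z$ takes each value in $[-\pi(M-1),\pi(M-1)]$ only once. The set in question is $[\la_1,\la_M]$, and $|\eps|\le\pi$ on it. For $x>\la_M$ we have $-\pi<\eps=z-\pi M\le\pi s+E/2$, and symmetrically for $x<\la_1$. Thus $E\le\max(\pi,\pi s+E/2)$, which means $E\le E_s$. Inserting this in \eqref{boot} gives (i) and (ii).

For such a solution, the Jacobian matrix of \eqref{logBethe} is $z'(\la_j)\delta_{jk}+2\pi K(\la_j-\la_k)$, which is positive definite. By \eqref{Gaudin} the Bethe vector is non-zero, so that $t(u)$ is an eigenvalue of $\cT(u)$.

\paragraph{Existence.}
In the variables $x_j=\la_j/b$, the system \eqref{logBethe} is smooth at $b=0$, where it reads $2M\arctan x_j=\pi(2j-M-1)$. By the implicit function theorem it has, for small $b$, an ordered solution with $\la_j=O(b)$. For this solution,
\[
   z(x)=2M\arctan(x/b)+4s\arctan2x+O(b)
\]
uniformly in $x$. The main term is increasing, with limits $\pm\pi(M+2s)$, so that $E\le E_s+O(b)$. The a priori bound then gives $E\le E_s$.

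We continue this solution in $b$. Since $E$ depends continuously on $b$ and on the ordered roots, the a priori bound keeps $E\le E_s$ along the way. The Jacobian therefore stays invertible. The roots stay bounded because $Y(\la_j)\ge E_s/2$. They cannot merge at any $b>0$, because the values $z(\la_j)$ are distinct. The solution thus extends continuously up to $b=\frac12$.

\paragraph{Identification of the state.}
At $b=0$ and $u=0$, equation \eqref{Rplus} gives
\[
   R_{0,2k}R_{0,2k-1}=P_{0,2k-1}(1-P_{2k-1,2k}),\qquad k\le M .
\]
So $\cT(0)$ has the right factor $\prod_{k\le M}(1-P_{2k-1,2k})$, which has rank one in sector $M$. As $b\to0$, all the eigenvalues of $\cT(0)$ in this sector other than the dominant one therefore tend to zero.

Choose $x\in(\la_1,\la_2)$ with $\fa(x)=1$. For small $b$ we have $|a(x)|\ge cb^M$, $|Q(x-i)|\ge1$ and $|Q(x)|\le Cb^M$, so that $|t(x)|\ge c$ by \eqref{TQ}. Also $|t(x)-t(0)|\le\|\cT(x)-\cT(0)\|=O(b)$. Hence $t(0)$ stays away from zero, and is the dominant eigenvalue for small $b$. By Section~\ref{sec-pos}, the dominant eigenvalue is simple and separated from the others for all $b\in(0,\frac12]$. By continuity $t(0)$ is still dominant at $b=\frac12$, where the corresponding eigenvector is $\psi_s$. \qed

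\section{Proof of Lemma~\ref{lem-WH}}\label{app-WH}

We follow the method of Kac \cite{Kac54}. The operator $K_{\nu_\La}$ is compact, and $e^{-|k|}<1$ for $k\neq0$, so that $K_{\nu_\La}<1$. Let $S_0=0,S_1,S_2,\dots$ be the random walk with step density $K$. The density of $S_k$ is $K_k(x)=\frac{k}{\pi(k^2+x^2)}$. We write $\mathbf P_k$ and $\mathbf E_k$ for the bridge conditioned on $S_k=0$.

Exactly one of the $k$ cyclic shifts of the steps of a bridge gives a path which stays below its starting point. Expanding the resolvent, we get
\[
  \Gamma^-_{\nu_\La}(\pm\La)\le\sum_{k\ge1}K_k(0)\,\mathbf P_k(S_j<0\text{ for }0<j<k)=\sum_{k\ge1}\frac1{\pi k^2}=\frac\pi6 .
\]

Let $X=\max_jS_j-\min_jS_j$ be the range of the bridge. Integrating over the starting point gives
\begin{equation}\label{trace}
   \tr K_{\nu_\La}^k=K_k(0)\,\mathbf E_k(2\La-X)_+=\frac{2\La}{\pi k}-K_k(0)\,\mathbf E_kX+K_k(0)\,\mathbf E_k(X-2\La)_+ .
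\end{equation}
The steps of the bridge are exchangeable, so Kac's identity $\mathbf E_k\max_jS_j=\sum_{j=1}^k\frac1j\,\mathbf E_k(S_j)_+$ applies. With $l=k-j\ge1$,
\[
  K_k(0)\,\mathbf E_k(S_j)_+=\int_0^\infty xK_j(x)K_l(x)\,dx=\frac{jl}{\pi^2}\,\frac{\ln(j/l)}{j^2-l^2},
\]
the case $j=l$ being understood as a limit. After symmetrization in $j$ and $l$, we obtain a Riemann sum:
\[
  K_k(0)\,\mathbf E_kX=\frac1{\pi^2}\sum_{\substack{j+l=k\\ j,l\ge1}}\frac{\ln(j/l)}{j-l}
  =\frac1{\pi^2}\int_0^1\ln\Big(\frac{t}{1-t}\Big)\frac{dt}{2t-1}+O\Big(\frac{\ln2k}k\Big).
\]
The error estimate holds because the integrand is monotone on each half of the interval, with logarithmic singularities at the ends. The integral equals $2\int_0^1u^{-1}\operatorname{artanh}u\,du=\pi^2/4$.

To bound the last term of \eqref{trace}, stop the free walk at the first time $j$ with $|S_j|>x$. By L\'evy's inequality, this happens before time $k$ with probability at most $Ck/x$. In that case $K_{k-j}(S_j)/K_k(0)\le k^2/x^2$. Hence $\mathbf P_k(X>2x)\le Ck^3/x^3$ and $\mathbf E_kX^2\le Ck^2$. Since $(X-2\La)_+\le X^2/\La$, we conclude that
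\[
   \tr K^k_{\nu_\La}=\frac{2\La}{\pi k}-\frac14+O\Big(\frac{\ln2k}k+\frac k\La\Big).
\]
We use this for $k\le\La$, and the bound $0\le\tr K_{\nu_\La}^k\le2\La/(\pi k)$ for $k>\La$. This gives
\begin{align*}
  \ln\cD_-(\nu_\La)&=-\sum_{k\ge1}\frac1k\tr K^k_{\nu_\La}=-\frac{\pi\La}3+\frac14\ln\La+O(1),\\
  \ln\cD_+(\nu_\La)&=\sum_{k\ge1}\frac{(-1)^{k-1}}k\tr K^k_{\nu_\La}=\frac{\pi\La}6+O(1),
\end{align*}
as claimed. \qed

\end{document}
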